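\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\be}{\mathbf{e}}
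\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}

\title[Ellipticity and the Kato estimate]{Optimal dependence on ellipticity in the Kato square root estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the constant in the Kato square root estimate on $\R^d$ depends on the ellipticity ratio $\kappa$ of the coefficients. For complex equations and systems in every dimension we show that it grows at most like $\kappa^{3/2}\sqrt{\log\kappa}$. We construct scalar equations for which it grows at least like $\kappa^{3/2-14/d}$. Hence $3/2$ is the optimal exponent that is independent of the dimension. The upper bound comes with a new proof of the Kato conjecture, in which a Bellman function of coarse-grained coefficient matrices replaces the $T(b)$ argument.
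\end{abstract}

\maketitle

\section{Introduction}

Let $d,N\geq1$ and $D\coloneqq dN$. Let $A\colon\R^d\to\C^{D\times D}$ be measurable and assume that
\begin{equation}\label{eq:ell}
\re A\coloneqq\tfrac12(A+A^*)\geq\lambda>0\quad\&\quad|A|\leq\Lambda
\end{equation}
almost everywhere. We call $\kappa\coloneqq\Lambda/\lambda$ the \textbf{ellipticity ratio}. The form $\int\la A\nabla u,\nabla v\ra$ on $\rH^1=\rH^1(\R^d;\C^N)$ defines an injective, maximal accretive operator $L=-\Div A\nabla$ in $\rL^2$. Scalar equations correspond to $N=1$.

\subsection{The square root problem}

The Kato conjecture asserts that $\dom(\sqrt L)=\rH^1$ and
\begin{equation}\label{eq:kato}
\|\sqrt Lv\|_2\leq C\|\nabla v\|_2\qquad(v\in\rH^1).
\end{equation}
It was proved by Coifman--McIntosh--Meyer \cite{CMM} for $d=1$ and by Auscher--Hofmann--Lacey--McIntosh--Tchamitchian \cite{AHLMT} in general, see \cite{AHMT} for systems. Later work has enlarged the class of boundary conditions and operators, see e.g.\ \cite{BEH,BR,Haardt,Nystrom}.

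Our starting point is the work of B\"ohnlein--Egert--Rehberg \cite{BER} on dynamical boundary conditions, where two kinds of tools meet. Their functional calculus comes from a Bellman function that operates on the sesquilinear form, and its angle can be estimated explicitly from the data of $A$. Their regularity theory imports consequences of \eqref{eq:kato}, which rests on harmonic analysis. One may ask whether \eqref{eq:kato} is also accessible by an argument of the first kind, and how large its constant really is.

For the closely related Cauchy integral on a Lipschitz graph, the second question has a classical answer: Murai \cite{Murai} and David \cite{David} found the exact growth of the norm in terms of the slope. For \eqref{eq:kato} in higher dimensions we are not aware of any result of this type. The stopping time argument in \cite{AHLMT} is run separately on narrow cones in $\C^d$, and already the number of cones is a power of $\kappa$ whose exponent grows with $d$.

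\subsection{Main results}

Our first result is a bound with the same exponent in all dimensions.

\begin{theorem}\label{thm:upper}
We have $\dom(\sqrt L)=\rH^1$, and there is $C$ depending only on $d$ and $N$ such that
\begin{equation}\label{eq:main}
\|\sqrt Lv\|_2\leq C\,\Lambda^{1/2}\,\kappa^{3/2}\sqrt{\log(2\kappa)}\,\|\nabla v\|_2\qquad(v\in\rH^1).
\end{equation}
The same holds if \eqref{eq:ell} is replaced by the weaker condition
\begin{equation}\label{eq:weak}
\re A\geq\Lambda\kappa^{-1}\quad\&\quad\re(A^{-1})\geq(\Lambda\kappa)^{-1}.
\end{equation}
\end{theorem}

Our second result shows that $3/2$ is the correct exponent, already for scalar equations. Let $\cC_d(\kappa)$ be the least constant for which \eqref{eq:kato} holds for all $A$ as in \eqref{eq:ell} with $N=1$, $\Lambda=1$ and $\lambda=1/\kappa$.

\begin{theorem}\label{thm:lower}
For every $d\geq1$ there is $c>0$ such that
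\[
\cC_d(\kappa)\geq c\,\kappa^{\max\{1,\;3/2-14/d\}}\qquad(\kappa\geq1).
\]
In particular, no estimate $\cC_d(\kappa)\leq C(d)\kappa^\gamma$ with a fixed $\gamma<3/2$ holds in all dimensions.
\end{theorem}

We do not determine the exact exponent in a fixed dimension, nor whether the logarithm in \eqref{eq:main} is needed. For the reverse inequality and for boundary conditions see Remarks~\ref{rem:reverse} and~\ref{rem:dynamic}.

The early approach to \eqref{eq:kato} by Coifman--Deng--Meyer \cite{CDM}, Fabes--Jerison--Kenig \cite{FJK} and Journ\'e \cite{Journe} was based on the expansion
\begin{equation}\label{eq:expansion}
\sqrt{-\Div(1-zB)\nabla}\;v=\sum_{n\geq0}z^n\,T_n(B)v
\end{equation}
and gave bounds for $T_n(B)$ that are exponential in $n$. These operators are higher-dimensional relatives of the Calder\'on commutators, whose polynomial growth is the core of \cite{CMM}, see \cite{HMP} for recent progress. Theorem~\ref{thm:upper} gives polynomial growth in every dimension.

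\begin{corollary}\label{cor:multi}
There is $C$ depending only on $d$ and $N$ such that for all bounded measurable $B\colon\R^d\to\C^{D\times D}$ and all $n\geq2$ we have
\[
\|T_n(B)v\|_2\leq C\sqrt{n\log n}\,\|B\|_\infty^n\|\nabla v\|_2\qquad(v\in\rH^1).
\]
\end{corollary}

\subsection{Discussion of the proofs}

We do not use the known solution of the Kato problem. Instead, we borrow from homogenization theory. Treating gradients and fluxes as independent variables turns $L$ into a minimization problem, an idea due to Cherkaev--Gibiansky \cite{CG} and Fannjiang--Papanicolaou \cite{FP}. This problem attaches a Hermitian matrix $\Gamma_Q$ to each cube $Q$. These coarse-grained matrices, their subadditivity, and the principle that a small additivity defect forces minimizers to be flat and close to solutions go back to Armstrong--Smart \cite{AS} and Armstrong--Mourrat \cite{AM}. Armstrong--Kuusi \cite{AK} developed them for random coefficients of high contrast.

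We apply this machinery to one fixed coefficient function. In Section~\ref{sec:coarse} the Bellman function $\tr(\Gamma^2)+\kappa\tr\Gamma$ shows that the additivity defects form a Carleson measure. The main difficulty is to turn a small defect into approximate solutions without losing further powers of $\kappa$, as Caccioppoli's inequality would. Proposition~\ref{prop:key} achieves this through an exact cancellation in a div--curl identity.

The examples for Theorem~\ref{thm:lower} are built in Section~\ref{sec:lower}. We design a periodic structure that fills a volume fraction of only about $\kappa^{-2}$, contributes almost the maximal amount to a quadratic functional at its own scale, and is nearly invisible from larger scales. About $\kappa^2$ copies at different scales fit into one cube.

\subsection{Notation}

We write $\la p,q\ra=p\cdot\overline q$, and $H[p]\coloneqq\la Hp,p\ra$ for Hermitian $H$. Cubes are parallel to the axes, and $Q_r(x)$ has center $x$ and side length $r$. The mean over $Q$ is $\la f\ra_Q=\fint_Qf$. We let $\ch_n(Q)$ be the partition of $Q$ into $3^{nd}$ congruent cubes and denote arithmetic means by $\avg$. Constants implicit in $\lesssim$ and $\simeq$ depend only on $d$ and $N$.

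\section{$\rL^2$-theory}\label{sec:L2}

In Sections~\ref{sec:L2}--\ref{sec:upper} we assume \eqref{eq:weak}. Dividing $A$ by $\Lambda$, we can take $\Lambda=1$. Let $S\coloneqq\re A$. Since $\re(A^{-1})=A^{-1}S(A^*)^{-1}=(A^*)^{-1}SA^{-1}$, we have
\begin{equation}\label{eq:S}
\kappa^{-1}\leq S\leq\kappa,\qquad A^*S^{-1}A=AS^{-1}A^*\leq\kappa,\qquad|Ap|^2\leq\kappa S[p].
\end{equation}

\subsection{Quadratic estimates}

For $v\in\rL^2$ and $t>0$ we set
\[
u_t\coloneqq(1+t^2L)^{-1}v\quad\&\quad\psi_t\coloneqq tLu_t=\frac{v-u_t}{t}.
\]
We use the following standard fact about injective, maximal accretive operators, see \cite{McIntosh} and \cite[Chap.~6 \& 7]{Haase}. A vector $v$ belongs to $\dom(\sqrt L)$ if and only if the integral below is finite, and then, with absolute constants,
\begin{equation}\label{eq:QE}
\|\sqrt Lv\|_2^2\simeq\int_0^\infty\|\psi_t\|_2^2\,\frac{\mathrm dt}{t}.
\end{equation}

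\subsection{Localization}

The next quantity measures how far $v$ is from solving $Lv=0$ on a cube.

\begin{definition}
For a cube $R$ of side length $r$ and $v\in\rH^1(R)$ let
\[
\cE(v;R)^2\coloneqq\inf_{f,g}\fint_R\Big(\frac{\kappa}{r^2}|f|^2+S^{-1}[A\nabla(v-f)-g]\Big),
\]
where $f\in\rH^1(R)$, and $g\in\rL^2(R;\C^D)$ satisfies $\Div g=0$ in $R$.
\end{definition}

This is a seminorm in $v$. It is measurable in the center of $R$, because after a translation it is an infimum of continuous functions.

\begin{lemma}\label{lem:local}
For $v\in\rH^1$ we have
\[
\int_0^\infty\|\psi_t\|_2^2\,\frac{\mathrm dt}{t}\lesssim\sum_{r\in3^\Z}\int_{\R^d}\cE(v;Q_r(x))^2\d x.
\]
\end{lemma}

\begin{proof}
Let $R=Q_r(x)$ with $r\geq\sqrt\kappa\,t$ and let $f,g$ be admissible. Put $h\coloneqq A\nabla(v-f)-g$ and $w\coloneqq t\psi_t-f$. Then
\[
-\Div A\nabla w+t^{-2}w=-\Div h-t^{-2}f\quad\text{in }R.
\]
We test with $\zeta^2w$, where $\zeta\in\mathrm C_c^\infty(R)$ satisfies $0\leq\zeta\leq1$, $\zeta=1$ on $Q_{r/3}(x)$ and $|\nabla\zeta|\lesssim1/r$. By \eqref{eq:S} we have $|A\nabla w|^2\leq\kappa S[\nabla w]$ and $|h|^2\leq\kappa S^{-1}[h]$. Taking real parts and using Young's inequality, we get
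\[
t^{-2}\int_R\zeta^2|w|^2\lesssim\int_R\big(\kappa r^{-2}|w|^2+t^{-2}|f|^2+S^{-1}[h]\big).
\]
In terms of $\psi_t$ this gives
\[
\fint_{Q_{r/3}(x)}|\psi_t|^2\lesssim\frac{\kappa t^2}{r^2}\fint_R|\psi_t|^2+\frac{r^2}{\kappa t^2}\,\cE(v;R)^2.
\]
We integrate in $x$ and take $r\in3^\Z$ with $C_0\sqrt\kappa\,t\leq r<3C_0\sqrt\kappa\,t$. For large $C_0=C_0(d,N)$ the first term on the right is absorbed. Integration in $t$ finishes the proof.
\end{proof}

\section{Coarse-grained matrices}\label{sec:coarse}

The first two subsections contain the complex version of material from \cite{AM,AK}. We include the short proofs.

\subsection{Doubling the variables}

On $\C^{2D}$ let $\omega(p,q)\coloneqq(q,p)$. For almost every $x$, each $P=(p,q)$ splits uniquely as
\[
P=(p_+,Ap_+)+(p_-,-A^*p_-),\qquad 2Sp_+=A^*p+q,\quad2Sp_-=Ap-q.
\]
Let $W=W(x)$ be the involution that changes the sign of the second summand. The two subspaces in this splitting are orthogonal for the Hermitian form $\omega$. Hence $\bA\coloneqq\omega W$ is Hermitian and
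\[
\bA[P]=2S[p_+]+2S[p_-]=\tfrac12S^{-1}[A^*p+q]+\tfrac12S^{-1}[Ap-q].
\]
Thus $W$ is self-adjoint and isometric for the inner product given by $\bA$. From \eqref{eq:S} we get $\bA\leq2\kappa$. Since $\bA^{-1}=\omega\bA\omega$, we conclude that
\begin{equation}\label{eq:A}
(2\kappa)^{-1}\leq\bA\leq2\kappa,\qquad\bA W=\omega,\qquad\bA[P-WP]=2S^{-1}[Ap-q].
\end{equation}

\subsection{The cell problem}

For a cube $Q$ we equip $\rL^2(Q;\C^{2D})$ with the inner product $(X,Y)_Q\coloneqq\fint_Q\la\bA X,Y\ra$ and norm $\|\cdot\|_Q$. We consider the closed subspace
\[
\cX(Q)\coloneqq\big\{(\nabla v,g)\colon v\in\rH^1(Q),\ \Div g=0\text{ in }Q\big\}.
\]

\begin{definition}
For $\xi\in\C^{2D}$ let $Z_Q\xi\in\cX(Q)$ be determined by
\begin{equation}\label{eq:Z}
(X,Z_Q\xi)_Q=\big\la\la X\ra_Q,\xi\big\ra\qquad(X\in\cX(Q)).
\end{equation}
The \textbf{coarse-grained matrix} of $Q$ is given by $\Gamma_Q\xi\coloneqq\la Z_Q\xi\ra_Q$.
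\end{definition}

We have $\la\Gamma_Q\xi,\xi'\ra=(Z_Q\xi,Z_Q\xi')_Q$, so $\Gamma_Q$ is Hermitian. It is measurable in the center of $Q$, since $\Gamma_Q[\xi]$ is the supremum of $2\re\la\la X\ra_Q,\xi\ra-\|X\|_Q^2$ over $\cX(Q)$.

\begin{lemma}\label{lem:cell}
Let $\xi,\xi'\in\C^{2D}$.
\begin{enumerate}
\item[(i)] We have $WZ_Q\xi=\omega\xi+(\nabla f,g)$, where $f\in\rH^1_0(Q)$ and $g$ is orthogonal to $\nabla\rH^1(Q)$. In particular, $WZ_Q\xi$ belongs to $\cX(Q)$ and has mean $\omega\xi$.
\item[(ii)] We have $((1\pm W)Z_Q\xi,(1\pm W)Z_Q\xi')_Q=2\la(\Gamma_Q\pm\omega)\xi,\xi'\ra$.
\item[(iii)] We have $(2\kappa)^{-1}\leq\Gamma_Q\leq2\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Z}, the field $\bA Z_Q\xi-\xi$ is orthogonal to $\cX(Q)$ in the unweighted sense. So it has the form $(g,\nabla f)$ with $f,g$ as claimed, and (i) follows on applying $\omega$. By (i) and \eqref{eq:Z} we have $(WZ_Q\xi,Z_Q\xi')_Q=\la\omega\xi,\xi'\ra$, which gives (ii). For (iii) apply $|\la X\ra_Q|^2\leq2\kappa\|X\|_Q^2$ to $Z_Q\xi$ and to $WZ_Q\xi$.
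\end{proof}

\subsection{The Bellman function}

\begin{definition}
Let $n_0\coloneqq\lceil\log_3\kappa\rceil$ and $b(Q)\coloneqq\tr(\Gamma_Q^2)+\kappa\tr\Gamma_Q$. The \textbf{defects} of $Q$ are
\[
\delta_n(Q)\coloneqq\avg_{R\in\ch_n(Q)}b(R)-b(Q)\quad\&\quad\eps(Q)^2\coloneqq\sum_{n\geq1}3^{-n}\delta_{n+n_0}(Q).
\]
For a field $X\in\rL^2(Q)$ we set
\[
[X]_Q^2\coloneqq\sum_{n\geq1}3^{-n}\avg_{R\in\ch_n(Q)}|\la X\ra_R-\la X\ra_Q|^2.
\]
\end{definition}

\begin{lemma}\label{lem:defect}
Let $|\xi|=1$.
\begin{enumerate}
\item[(i)] We have $\avg_{R\in\ch_n(Q)}\big(|\Gamma_R-\Gamma_Q|^2+\kappa\|(Z_R-Z_Q)\xi\|_R^2\big)\leq\delta_n(Q)$.
\item[(ii)] We have $\delta_n(Q)\leq\delta_{n+1}(Q)$, and $\delta_n(R)\leq3^d\delta_{n+1}(Q)$ for $R\in\ch_1(Q)$.
\item[(iii)] We have $[Z_Q\xi]_Q+[WZ_Q\xi]_Q\lesssim\eps(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\Gamma\coloneqq\avg_R\Gamma_R$. The restriction of $Z_Q\xi$ to $R$ belongs to $\cX(R)$, so \eqref{eq:Z} yields $\avg_R(Z_Q\xi,Z_R\xi)_R=\Gamma_Q[\xi]$. Hence
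\[
\avg_R\|(Z_R-Z_Q)\xi\|_R^2=(\overline\Gamma-\Gamma_Q)[\xi],
\]
and in particular $\overline\Gamma\geq\Gamma_Q$. Now (i) follows from
\[
\delta_n(Q)=\avg_R\tr\big((\Gamma_R-\Gamma_Q)^2\big)+2\tr\big(\Gamma_Q(\overline\Gamma-\Gamma_Q)\big)+\kappa\tr(\overline\Gamma-\Gamma_Q),
\]
where all terms are non-negative. Part (ii) follows from the identity $\delta_{k+n}(Q)=\delta_k(Q)+\avg_{R\in\ch_k(Q)}\delta_n(R)$. For (iii) we write
\begin{align*}
\la Z_Q\xi\ra_R-\Gamma_Q\xi&=(\Gamma_R-\Gamma_Q)\xi+\la(Z_Q-Z_R)\xi\ra_R,\\
\la WZ_Q\xi\ra_R-\omega\xi&=\la W(Z_Q-Z_R)\xi\ra_R.
\end{align*}
By \eqref{eq:A} and (i), both expressions have mean square $\lesssim\delta_n(Q)$ over $\ch_n(Q)$.
\end{proof}

\begin{proposition}\label{prop:carleson}
For every cube $T$ of side length $\ell$ we have
\[
\sum_{r\in3^\Z,\,r\leq\ell}\int_T\eps(Q_r(x))^2\d x\lesssim\kappa^2\log(2\kappa)\,|T|.
\]
\end{proposition}

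\begin{proof}
By Lemma~\ref{lem:cell}~(iii) we have $0\leq b\lesssim\kappa^2$. Let $\beta(r)\coloneqq\int_Tb(Q_r(x))\d x$. The centers of the cubes in $\ch_n(Q_r(x))$ are $x+y$ with fixed vectors $|y|\lesssim r$. Translating $T$ by $y$ changes it by a set of measure $\lesssim|T|r/\ell$. Therefore
\[
\int_T\delta_n(Q_r(x))\d x\leq\beta(3^{-n}r)-\beta(r)+C\kappa^2|T|\,r/\ell.
\]
The sum over $r\leq\ell$ telescopes and is $\lesssim n\kappa^2|T|$. It remains to note that $\sum_n3^{-n}(n+n_0)\lesssim\log(2\kappa)$.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{A div--curl estimate}

We fix a smooth $\chi\geq0$ with compact support in the unit cube, with mean $1$, and such that $\chi\geq1$ on the central cube of the first triadic partition. By scaling we transfer it to any cube $Q$, and we write
\[
\la X\ra_\chi\coloneqq\fint_Q\chi X,\qquad(X,Y)_\chi\coloneqq\fint_Q\chi\la\bA X,Y\ra,\qquad\|X\|_\chi^2\coloneqq(X,X)_\chi.
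\]
The following is a quantitative form of the div--curl lemma of Murat and Tartar \cite{Murat}. It does not involve $A$.

\begin{lemma}\label{lem:divcurl}
For $X,Y\in\cX(Q)$ we have $|\la X\ra_\chi-\la X\ra_Q|\lesssim[X]_Q$ and
\[
\Big|\fint_Q\chi\la\omega X,Y\ra-\big\la\omega\la X\ra_\chi,\la Y\ra_\chi\big\ra\Big|\lesssim[X]_Q[Y]_Q.
\]
\end{lemma}

\begin{proof}
We can assume that $Q$ is the unit cube. Both claims are unchanged if constants are added to $X$ and $Y$, so we let $\la X\ra_Q=\la Y\ra_Q=0$. Let $P_n$ average over the cubes in $\ch_n(Q)$. For $\varphi\in\rH^{1/2}(\R^d)$ we have
\[
\sum_{n\geq0}3^n\|\varphi-P_n\varphi\|_{\rL^2(Q)}^2\leq\sum_{n\geq0}3^{n(d+1)}\iint_{|x-y|\leq\sqrt d\,3^{-n}}|\varphi(x)-\varphi(y)|^2\lesssim\|\varphi\|_{\rH^{1/2}}^2.
\]
Since $\int_Q\la X,\varphi\ra=\sum_{n\geq0}\int_Q\la P_{n+1}X,\varphi-P_n\varphi\ra$, we obtain
\begin{equation}\label{eq:dual}
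\Big|\int_Q\la X,\varphi\ra\Big|\lesssim[X]_Q\|\varphi\|_{\rH^{1/2}},
\end{equation}
and likewise for $Y$. This proves the first claim and controls the product of the weighted means.

Write $X=(\nabla v,g)$ and $Y=(\nabla w,h)$, where $v$ and $w$ have mean zero. Ne\v{c}as' inequality \cite{Necas} and \eqref{eq:dual} give $\|v\|_{\rL^2(Q)}\lesssim\|\nabla v\|_{\rH^{-1}(Q)}\lesssim[X]_Q$. If $\zeta$ is a partial derivative of $\chi$, then \eqref{eq:dual} also gives $\|\zeta\nabla v\|_{\rH^{-1/2}}\lesssim[X]_Q$. Hence
\[
\|\zeta v\|_{\rH^{1/2}}\lesssim\|\zeta v\|_{\rH^{-1/2}}+\|\nabla(\zeta v)\|_{\rH^{-1/2}}\lesssim[X]_Q.
\]
As $\Div h=0$, we conclude from \eqref{eq:dual} for $Y$ that
\[
\Big|\int_Q\chi\la\nabla v,h\ra\Big|=\Big|\int_Q\la v\otimes\nabla\chi,h\ra\Big|\lesssim[X]_Q[Y]_Q.
\]
The term $\int_Q\chi\la g,\nabla w\ra$ is symmetric.
\end{proof}

\subsection{Approximate solutions with prescribed slope}

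By \eqref{eq:A} and Lemma~\ref{lem:cell}~(ii), the number $(\Gamma_R-\omega)[\xi]$ vanishes exactly if $WZ_R\xi$ consists of the gradient and the flux of a solution. We show that it is small for sufficiently many $\xi$.

\begin{proposition}\label{prop:key}
There is $c_0=c_0(d,N)\in(0,1]$ with the following property. Let $R$ be the central cube in $\ch_1(Q)$ and assume that $\eps\coloneqq\eps(Q)\leq c_0$. Then for every $p\in\C^D$ there is $q\in\C^D$ such that $\xi=(q,p)$ satisfies
\[
|\xi|\lesssim\kappa|p|\quad\&\quad(\Gamma_R-\omega)[\xi]\lesssim\kappa\eps^2|p|^2.
\]
\end{proposition}

\begin{proof}
\textbf{(1) A weighted version of \eqref{eq:Z}.} We claim that
\begin{equation}\label{eq:Zchi}
\big|(X,Z_Q\xi)_\chi-\big\la\la X\ra_\chi,\xi\big\ra\big|\lesssim\kappa^{-1/2}\eps\,|\xi|\,\|X\|_\chi\qquad(X\in\cX(Q)).
\end{equation}
Let $m_n$ be equal to $\inf_{R'}\chi$ on each $R'\in\ch_n(Q)$, and put $\chi_n\coloneqq m_n-m_{n-1}$. Then $\chi=\sum_{n\geq1}\chi_n$ and $0\leq\chi_n\lesssim3^{-n}$. By \eqref{eq:Z} on the cubes $R'$, the difference in \eqref{eq:Zchi} equals
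\[
\sum_{n\geq1}\avg_{R'\in\ch_n(Q)}\chi_n(R')\,(X,(Z_Q-Z_{R'})\xi)_{R'}.
\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:defect} yield the claim.

\textbf{(2) The cancellation.} For a unit vector $\nu\in\C^{2D}$ we define
\[
\nu'\coloneqq\omega\la Z_Q\nu\ra_\chi\quad\&\quad V\coloneqq Z_Q\nu'-WZ_Q\nu\in\cX(Q).
\]
Lemmas~\ref{lem:divcurl} and~\ref{lem:defect} give $|\omega\nu'-\Gamma_R\nu|\lesssim\eps$, so that $|\nu'|\lesssim1+|\Gamma_R\nu|\lesssim\kappa$. Since $\bA W=\omega$, we have
\[
\|V\|_\chi^2=(V,Z_Q\nu')_\chi-\fint_Q\chi\la\omega V,Z_Q\nu\ra.
\]
We apply \eqref{eq:Zchi} to the first term and Lemma~\ref{lem:divcurl} to the second. In both cases the main term is $\la\la V\ra_\chi,\nu'\ra$, and it cancels. As $[V]_Q\lesssim\eps(1+|\nu'|)$ and $[Z_Q\nu]_Q\lesssim\eps$, we are left with
\[
\|V\|_\chi^2\lesssim\kappa^{-1/2}\eps|\nu'|\,\|V\|_\chi+\eps^2(1+|\nu'|).
\]
Now $|\nu'|\lesssim\kappa$ implies $\|V\|_\chi^2\lesssim\eps^2(1+|\nu'|)$. We restrict to $R$ and replace $Z_Q$ by $Z_R$. By Lemma~\ref{lem:defect}~(i) the squared error is $\lesssim\kappa^{-1}\eps^2(1+|\nu'|^2)$. Hence
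\begin{equation}\label{eq:almost}
\|Z_R\nu'-WZ_R\nu\|_R^2\lesssim\eps^2(1+|\Gamma_R\nu|).
\end{equation}

\textbf{(3) Counting dimensions.} We have $\Gamma_R+\omega\geq\omega$, and $\omega$ has the eigenvalue $1$ with multiplicity $D$. So $\Gamma_R+\omega$ has orthonormal eigenvectors $\nu_1,\dots,\nu_D$ with eigenvalues $\mu_k\geq1$. By Lemma~\ref{lem:cell}~(ii) the fields $U_k\coloneqq(1+W)Z_R\nu_k$ are orthogonal with $\|U_k\|_R^2=2\mu_k$. Let $\xi_k\coloneqq\nu_k+\nu_k'$. Since $|\Gamma_R\nu_k|\leq\mu_k+1$, estimate \eqref{eq:almost} reads $\|Z_R\xi_k-U_k\|_R\lesssim\eps\|U_k\|_R$. By orthogonality, any combinations $\xi=\sum a_k\xi_k$ and $U=\sum a_kU_k$ satisfy
\[
\|Z_R\xi-U\|_R\lesssim\eps\|U\|_R.
\]
For small $c_0$ it follows that $\|U\|_R^2\leq2\Gamma_R[\xi]$. In particular, the $\xi_k$ span a space $\mathcal P$ of dimension $D$. Since $WU=U$, we obtain for $\xi\in\mathcal P$ that
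\begin{equation}\label{eq:gap}
2(\Gamma_R-\omega)[\xi]=\|(1-W)(Z_R\xi-U)\|_R^2\lesssim\eps^2\,\Gamma_R[\xi].
\end{equation}
Write $\xi=(q,p)$. After decreasing $c_0$, \eqref{eq:gap} and Lemma~\ref{lem:cell}~(iii) give
\[
(2\kappa)^{-1}|\xi|^2\leq\Gamma_R[\xi]\leq2\omega[\xi]\leq4|p||\xi|.
\]
Thus $|\xi|\leq8\kappa|p|$ and $\Gamma_R[\xi]\leq32\kappa|p|^2$. The map $\mathcal P\ni\xi\mapsto p\in\C^D$ is therefore injective, hence surjective, and \eqref{eq:gap} completes the proof.
\end{proof}

\begin{corollary}\label{cor:affine}
Let $R$ be the central cube in $\ch_1(Q)$ and let $l_p$ be an affine function with gradient $p$. Then $\cE(l_p;R)^2\lesssim\kappa\,\eps(Q)^2|p|^2$.
\end{corollary}

\begin{proof}
Let $|p|=1$ and $\eps\coloneqq\eps(Q)$. The choice $f=0$, $g=0$ gives $\cE(l_p;R)^2\leq\kappa$, so we can assume $\eps\leq c_0$. With $\xi$ from Proposition~\ref{prop:key} we set
\[
Y_n\coloneqq\sum_{R'\in\ch_n(R)}\1_{R'}WZ_{R'}\xi=(p+\nabla f_n,g_n)\qquad(n\geq0).
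\]
By Lemma~\ref{lem:cell}~(i) we have $f_n\in\rH^1_0(R')$ for each $R'\in\ch_n(R)$, and $\Div g_n=0$ in $R$. Lemma~\ref{lem:defect} and $|\xi|\lesssim\kappa$ give
\begin{equation}\label{eq:Y}
\|Y_n-Y_0\|_R^2\lesssim\kappa\,\delta_{n+1}(Q).
\end{equation}
We use the competitor $(f,g)=(-f_{n_0},g_{n_0})$. By \eqref{eq:A}, Lemma~\ref{lem:cell}~(ii) and \eqref{eq:Y},
\begin{align*}
\fint_RS^{-1}[A(p+\nabla f_{n_0})-g_{n_0}]&=\tfrac12\|(1-W)Y_{n_0}\|_R^2\\
&\lesssim(\Gamma_R-\omega)[\xi]+\kappa\,\delta_{n_0+1}(Q)\lesssim\kappa\eps^2.
\end{align*}
Let $r$ be the side length of $R$. Poincar\'e's inequality on the cubes in $\ch_n(R)$ shows that $f_n\to0$ in $\rL^2(R)$ and that
\[
\Big(\fint_R|f_n-f_{n+1}|^2\Big)^{1/2}\lesssim3^{-n}r\sqrt\kappa\,\|Y_n-Y_{n+1}\|_R\lesssim3^{-n}r\kappa\,\delta_{n+2}(Q)^{1/2}.
\]
We sum over $n\geq n_0$. Since $3^{-n_0}\kappa\leq1$, this gives $\fint_R|f_{n_0}|^2\lesssim r^2\eps^2$, as required.
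\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $v\in\rH^1$, let $R=Q_r(x)$ and put $p=p_r(x)\coloneqq\la\nabla v\ra_R$. We have $\cE(v;R)\leq\cE(v-l_p;R)+\cE(l_p;R)$.

Let $v_r$ be the convolution of $v$ with a Gaussian of width $r$ and integral $1$. The choice $f=v-v_r$, $g=0$ gives
\[
\cE(v-l_p;R)^2\leq\kappa\fint_R\big(r^{-2}|v-v_r|^2+|\nabla v_r-p|^2\big).
\]
By Plancherel's theorem, the integral of the right-hand side in $x$ is
\[
\lesssim\kappa\int_{\R^d}\min\{r|\zeta|,(r|\zeta|)^{-1}\}^2\,|\widehat{\nabla v}(\zeta)|^2\d\zeta.
\]
The sum over $r\in3^\Z$ is therefore $\lesssim\kappa\|\nabla v\|_2^2$.

For the other term we use Corollary~\ref{cor:affine}. The non-tangential maximal function of $p_r(x)$ is dominated by the Hardy--Littlewood maximal function of $\nabla v$. Hence Carleson's embedding theorem \cite[Chap.~II, \S2]{Stein} and Proposition~\ref{prop:carleson} give
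\[
\kappa\sum_{r\in3^\Z}\int_{\R^d}\eps(Q_{3r}(x))^2|p_r(x)|^2\d x\lesssim\kappa^3\log(2\kappa)\|\nabla v\|_2^2.
\]
By Lemma~\ref{lem:local} and \eqref{eq:QE} we obtain $v\in\dom(\sqrt L)$ and \eqref{eq:main}.

The same applies to $L^*$. For $u\in\dom(L)$ we have $\kappa^{-1}\|\nabla u\|_2^2\leq|\la\sqrt Lu,\sqrt{L^*}u\ra|$, and so
\begin{equation}\label{eq:reverse}
\|\nabla u\|_2\lesssim\kappa^{5/2}\sqrt{\log(2\kappa)}\,\|\sqrt Lu\|_2.
\end{equation}
Since $\dom(L)$ is a core for $\sqrt L$, it follows that $\dom(\sqrt L)\subseteq\rH^1$.
\end{proof}

\begin{remark}\label{rem:reverse}
We do not claim that \eqref{eq:reverse} is optimal. If $|A|\leq1$, then by duality the best constant in \eqref{eq:reverse} for $L^*$ is at least the best constant in \eqref{eq:kato} for $L$. So the optimal dimension-independent exponent in \eqref{eq:reverse} lies between $3/2$ and $5/2$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
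Let $\|B\|_\infty=1$, $|z|<1$ and $A=1-zB$. Then $\re A\geq1-|z|$, and $|p-Ap|\leq|p|$ implies $\re(A^{-1})\geq1/2$. So \eqref{eq:weak} holds with $\kappa^2=2/(1-|z|)$ and $\Lambda=2/\kappa$, and \eqref{eq:main} becomes
\[
\|\sqrt Lv\|_2\lesssim\kappa\sqrt{\log(2\kappa)}\,\|\nabla v\|_2.
\]
The truncations $\frac2\pi\int_{1/k}^k\psi_t\,\frac{\mathrm dt}t$ are holomorphic in $z$. By the functional calculus of $L$, their norms are $\lesssim\|\sqrt Lv\|_2$ and they converge to $\sqrt Lv$. Hence \eqref{eq:expansion} is holomorphic in the unit disc. Cauchy's estimate on $|z|=1-1/n$ gives the claim.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $N=1$. We denote the first coordinate of $\R^d$ by $x_0$ and its unit vector by $e$. We fix $v\in\mathrm C_c^\infty(\R^d)$ with $\nabla v=e$ on $(0,1)^d$. We work with coefficients
\[
A=(1-K)^{-1},\qquad K\text{ bounded, measurable and skew-Hermitian},
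\]
and $u_t$, $\psi_t$ are as in Section~\ref{sec:L2}. Let $s(\tau)\coloneqq\operatorname{sgn}\sin(2\pi\tau)$.

\subsection{Two reductions}

Lower bounds for $\psi_t$ come from \textbf{test pairs} $(z,j)$. These consist of a function $z\in\rH^1$ and a field $j\in\rL^2$ with $\Div j\in\rL^2$, both compactly supported in $(0,1)^d$.

\begin{lemma}\label{lem:test}
For every test pair and all $t>0$ we have
\[
\Big|\int e\cdot j\Big|\leq\|\nabla v\|_2\,\|(1+K)j-\nabla z\|_2+\|\psi_t\|_2\big(t^{-1}\|z\|_2+t\|\Div j\|_2\big).
\]
\end{lemma}

\begin{proof}
The flux $h\coloneqq A\nabla u_t$ satisfies $-\Div h=\psi_t/t$ and $\re\la h,\nabla u_t\ra=|h|^2$. Testing with $t\psi_t=v-u_t$ gives $\|h\|_2\leq\|\nabla v\|_2$. Since $\nabla v=(1-K)h+t\nabla\psi_t$, we have
\[
\int\la\nabla v,j\ra=\int\la h,(1+K)j-\nabla z\ra+\int\psi_t\,\overline{(t^{-1}z-t\Div j)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:laminate}
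If $M\geq1$ and $|K|\leq M$, then $\cC_d(10M)^2\gtrsim M\int_0^\infty\|\psi_t\|_2^2\,\frac{\mathrm dt}t$.
\end{lemma}

\begin{proof}
Let $\Delta_k$ be the diagonal matrix with entries $s(kx_l)$, where $x_l$ runs through the $d$ coordinates. Put $A_k\coloneqq(1-K+2\i M\Delta_k)^{-1}$. Then $A_k^{-1}=1+\i H$, where $H$ is Hermitian and its eigenvalues have modulus in $[M,3M]$. So $MA_k$ satisfies \eqref{eq:ell} with $\Lambda=1$ and $\lambda=1/(10M)$. If $u_t^k$ and $\psi_t^k$ correspond to $A_k$, then \eqref{eq:QE} gives
\[
\cC_d(10M)^2\|\nabla v\|_2^2\gtrsim M\int_0^\infty\|\psi_t^k\|_2^2\,\frac{\mathrm dt}t.
\]
By Fatou's lemma it suffices to show that $u_t^k\to u_t$ weakly for each $t$.

The functions $u_t^k$ are bounded in $\rH^1$, and $h_k\coloneqq A_k\nabla u_t^k$ and $\Div h_k=t^{-2}(u_t^k-v)$ are bounded in $\rL^2$. Let $\tilde s$ be a periodic primitive of $s$. The $l$-th component of $\Delta_kh_k$ equals
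\[
k^{-1}\big(\Div(\tilde s(kx_l)h_k)-\tilde s(kx_l)\Div h_k\big),
\]
which tends to $0$ in distributions. Hence every weak limit point $(u,h)$ satisfies $\nabla u=(1-K)h$ and $u-t^2\Div h=v$. This means that $u=u_t$.
\end{proof}

\subsection{Linear growth in every dimension}

The first example is in the spirit of David's curve \cite{David}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 1]
Let $M\geq1$ be an integer and let $1>p_1>p_2>\dots$ be powers of $2$. For $x_0\in(0,1)$ we define
\[
B_0\coloneqq0,\qquad B_k\coloneqq B_{k-1}+\1_{\{|B_{k-1}|<M\}}\,s(x_0/p_k).
\]
This is a simple random walk stopped at $\pm M$. Its expected number of visits to $0$ is $M$. So there is $J$, independent of the $p_k$, such that the sets $O_k\coloneqq\{B_{k-1}=0\}$ satisfy $\sum_{k\leq J}|O_k|\geq M/2$. Let $K\coloneqq\i B_J$ for $x_0\in(0,1)$ and $K\coloneqq0$ otherwise.

Let $k\leq J$ with $|O_k|>0$. We pick a smooth $\zeta_k$ with compact support in the interior of $O_k\times(0,1)^{d-1}$ such that $0\leq\zeta_k\leq1$ and $\int\zeta_k\geq|O_k|/2$. Let $\phi(\tau)\coloneqq1+\frac{\i\pi}2\sin(2\pi\tau)$. Then $(1+\i s)\phi$ has mean zero and hence a periodic primitive $\tilde\phi$. We use the test pair
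\[
j\coloneqq\zeta_k\,\phi(x_0/p_k)\,e,\qquad z\coloneqq\zeta_k\Big(p_k\tilde\phi(x_0/p_k)+\i\phi(x_0/p_k)\int_0^{x_0}(B_J-B_k)\Big).
\]
The last integral is at most $2p_{k+1}$ in modulus. Therefore
\[
|(1+K)j-\nabla z|\lesssim p_k\|\nabla\zeta_k\|_\infty+p_{k+1}/p_k.
\]
As $\zeta_k$ depends only on $p_1,\dots,p_{k-1}$, we can make these errors as small as we like by choosing the $p_k$ successively. Then $\|z\|_2\lesssim p_k|O_k|^{1/2}$ and $\|\Div j\|_2\lesssim p_k^{-1}|O_k|^{1/2}$, while $\re\int e\cdot j\geq|O_k|/2$. Lemma~\ref{lem:test} gives $\|\psi_t\|_2^2\gtrsim|O_k|$ for $t\in(p_k,2p_k)$. Summing in $k$ and using Lemma~\ref{lem:laminate}, we get $\cC_d(10M)\gtrsim M$. Since $\cC_d$ is increasing and $\cC_d\geq1$, we conclude that $\cC_d(\kappa)\gtrsim\kappa$ for all $\kappa\geq1$.
\end{proof}

\subsection{A sparse periodic structure}

From now on $d\geq8$ and $n\coloneqq\lfloor d/2\rfloor-2\geq2$. We write points of $\R^d$ as $(x,y)$ with $x=(x_0,\dots,x_n)$. There are at least $n+3$ coordinates in $y$. We name $n+3$ of them $y_0,\dots,y_n,y_*,y_\dagger$, with unit vectors $\be_0,\dots,\be_n,\be_*,\be_\dagger$. Functions of $x$ are also regarded as functions on $\R^d$. `Periodic' means $\Z^{n+1}$-periodic in $x$, and the \textbf{density} of a periodic set is the measure of its intersection with $(0,1)^{n+1}$.

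Let $1/\eta$ be a large integer and $\ell_m\coloneqq\eta^{n+1-m}$ for $0\leq m\leq n+1$. With $h_{a,b}\coloneqq\frac ba\1_{[0,a]+b\Z}$ we set
\[
\Phi_m(x)\coloneqq h_{\ell_m,\ell_n}(x_0)\prod_{l=1}^mh_{\ell_m,\ell_{m+1}}(x_l)\qquad(0\leq m\leq n).
\]
Then $\Phi_m=\eta^{-n}\1_{U_m}$ for a periodic set $U_m$ of density $\eta^n$. The set $U_0$ consists of very thin sheets orthogonal to $e$, whereas $U_n$ consists of tubes of width $\eta$. In electrical terms, we shall draw power from a current that crosses the sheets and carry it to the tubes along a sparse network. The next lemma provides the network.

\begin{lemma}\label{lem:network}
For $0\leq m<n$ there are a real periodic field $\Pi_m$ on $\R^{n+1}$ and a periodic union $T_m$ of closed cubes of the grid $\ell_m\Z^{n+1}$ such that:
\begin{enumerate}
\item[(i)] $\Div\Pi_m=\Phi_m-\Phi_{m+1}$.
\item[(ii)] $|\Pi_m|\lesssim\ell_m\eta^{-n-1}$, and $|\Pi_m\cdot e|\leq\ell_0\eta^{-n}$ on $U_0$.
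\item[(iii)] $\Pi_m$, $\Phi_m$ and $\Phi_{m+1}$ vanish outside $T_m$, and $T_m$ has density $\lesssim\eta^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass from $\Phi_m$ to $\Phi_{m+1}$ by changing one factor at a time, in the order $x_1,\dots,x_m,x_0,x_{m+1}$. The old factor in $x_{m+1}$ is $1$. In the step for $x_l$, the old factor minus the new one has mean zero. We multiply its primitive vanishing at $0$ by the other factors, and take the result as the $l$-th component of $\Pi_m$. The remaining components are zero. This gives (i).

For $l\neq0$ the primitive is bounded by $\ell_{m+2}$. The product of the other factors is $\eta^{1-n}$ times the indicator function of a set of density $\eta^{n-1}$.

For $l=0$ the primitive is supported in $[0,\ell_{m+1}]+\ell_n\Z$. It is bounded by $\ell_n$ everywhere and by $\ell_0\eta^{m-n}$ on $[0,\ell_0]+\ell_n\Z$. The product of the other factors is $\eta^{-m}$ times the indicator function of a set of density $\eta^m$.

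All of these sets are unions of grid cubes, and (ii) and (iii) follow.
\end{proof}

As in Sou\v{c}ek's examples \cite{Soucek}, we first prescribe fields and then fit the coefficients to them.

\begin{proposition}\label{prop:structure}
Let $M\coloneqq\eta^{-n/2-2}$. There is a closed periodic set $E$ of density $\theta\lesssim\eta^{n-1}\log^{n+1}(1/\eta)$, and on $\R^d$ there are a skew-Hermitian $K$ with $|K|\lesssim M\1_E$, bounded fields $\sigma,j$ and bounded Lipschitz functions $w,z$, such that:
\begin{enumerate}
\item[(i)] $|\sigma-e|\lesssim\1_E$ and $|j-e|\lesssim\eta^{1-n/2}\1_E$. The field $\sigma-e$ depends only on $x$ and has only $y$-components.
\item[(ii)] $|(1+K)\sigma-e-\nabla w|\lesssim\1_E+\eta^n$ and $|(1+K)j-\nabla z|\lesssim\eta^{1-n/2}\1_E+\eta^n$.
\item[(iii)] $|\nabla w|\lesssim M$, $|z|\lesssim1+M\eta\1_E$ and $|\Div j|\leq\eta^{n/2+1}\Phi_n$.
\end{enumerate}
\end{proposition}

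\begin{proof}
We put $g_m\coloneqq\Div\Pi_m$ for $m<n$, and $g_n\coloneqq\Phi_n$, $\Pi_n\coloneqq0$, $T_n\coloneqq U_n$. Thus $\sum_{m=0}^ng_m=\Phi_0$. We also put $\ell_*\coloneqq\ell_0$ and $T_*\coloneqq T_0$.

\textbf{(1) Potentials.} For $m\in\{0,\dots,n,*\}$ let
\[
\rho_m(x)\coloneqq\min\Big\{\frac{\dist(x,T_m)}{\ell_m},\,3n\log\frac1\eta\Big\},\quad\varphi_m\coloneqq\mathrm e^{\i y_m/\ell_m},\quad F_m\coloneqq-\i\ell_m\mathrm e^{-\rho_m}\varphi_m.
\]
Let $E$ be the union of the sets $\{\dist(\cdot,T_m)\leq3n\ell_m\log(1/\eta)\}$. Its density is as claimed, because $T_m$ is a union of cubes of side length $\ell_m$. We have
\[
\nabla F_m=\mathrm e^{-\rho_m}\varphi_m(\be_m+\i\ell_m\nabla\rho_m).
\]
Hence $|\nabla F_m|\lesssim1$ everywhere, $\nabla F_m=\varphi_m\be_m$ almost everywhere on $T_m$, and $|\nabla F_m|=\eta^{3n}$ outside $E$. We lift a field $V$ on $\R^{n+1}$ to $\R^d$ by
\[
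V^\uparrow\coloneqq V-\i\sum_{m\in\{0,\dots,n,*\}}\ell_m(V\cdot\nabla\rho_m)\,\be_m.
\]
Then $|V^\uparrow|\lesssim|V|$ and $V^\uparrow\cdot\nabla F_m=0$ for all $m$. Note that the dot denotes the bilinear product. Finally, we set
\[
F\coloneqq\sum_{m=0}^nF_m\quad\&\quad G\coloneqq\int_0^{x_0}h_{\ell_0,\ell_n}+\eta^{-n}F_*,
\]
so that $\nabla G=\Phi_0e+\eta^{-n}\nabla F_*$ and $|G-x_0|\lesssim\eta$.

\textbf{(2) Currents.} For $0\leq m\leq n$ let $\gamma_m\coloneqq\i\ell_0^{-1}(\Pi_m\cdot e)\1_{U_0}$, and let $\gamma\coloneqq\sum_m\gamma_m$. Then $|\gamma_m|\leq\eta^{-n}$, and $\gamma_m$ vanishes outside $T_m\cap T_*$. We define
\begin{align*}
c_m&\coloneqq\overline{\varphi_m}\Big(\frac{\i}{\ell_m}\Pi_m^\uparrow+g_m\be_m\Big)+\gamma_m\overline{\varphi_m\varphi_*}\Big(\be_m-\frac{\ell_0}{\ell_m}\be_*\Big),\\
c&\coloneqq\sum_{m=0}^nc_m+\eta^{-n-1}\1_E\,\be_\dagger,\\
a&\coloneqq e^\uparrow+\eta^n\,\overline\gamma\,\be_*.
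\end{align*}
Lemma~\ref{lem:network} gives $|c|\lesssim\eta^{-n-1}\1_E$ and $|a-e|\lesssim\1_E$.

The second summand of $c_m$ is divergence free, and so is $\1_E\be_\dagger$. The field $\Pi_m^\uparrow$ has no $\be_m$-component, since $\nabla\rho_m=0$ almost everywhere on $T_m$. Hence $\Div c_m=\i\ell_m^{-1}\overline{\varphi_m}(\Div\Pi_m-g_m)$. This vanishes for $m<n$, and we obtain
\begin{equation}\label{eq:divc}
|\Div c|=\eta^{-1}\Phi_n.
\end{equation}
Using the properties of the lift, we compute
\begin{align*}
c_m\cdot\nabla F&=g_m+\gamma_m\overline{\varphi_*},&
c_m\cdot\nabla G&=\ell_m^{-1}\overline{\varphi_m}\big(\i(\Pi_m\cdot e)\Phi_0-\ell_0\eta^{-n}\gamma_m\big)=0,\\
a\cdot\nabla F&=0,&
a\cdot\nabla G&=\Phi_0+\overline\gamma\varphi_*.
\end{align*}
Summing in $m$, we arrive at
\begin{equation}\label{eq:compatible}
a\cdot\nabla F=c\cdot\nabla G=0\quad\&\quad c\cdot\nabla F=\overline{a\cdot\nabla G}.
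\end{equation}

\textbf{(3) Coefficients.} For $x\notin E$ let $K\coloneqq0$. For $x\in E$ consider the $d\times2$ matrices
\[
P\coloneqq\big(\overline a,\ \eta^{n+1}\overline c\big)\quad\&\quad Y\coloneqq M\big(\nabla F,\ -\eta^{n+1}\nabla G\big).
\]
We have $|P|\lesssim1$ and $|Y|\lesssim M$, and $P^*Y$ is skew-Hermitian by \eqref{eq:compatible}. The rows of $P$ that correspond to $x_0$ and $y_\dagger$ form a triangular matrix with unit diagonal. Inverting it gives a left inverse $P^+$ of $P$ with $|P^+|\lesssim1$. The matrix
\[
K\coloneqq YP^+-(YP^+)^*-(P^+)^*(P^*Y)P^+
\]
is skew-Hermitian with $|K|\lesssim M$ and $KP=Y$. So on $E$ we have $K\overline a=M\nabla F$ and $K\overline c=-M\nabla G$. We set
\[
\sigma\coloneqq\overline a,\qquad j\coloneqq\overline a+M^{-1}\overline c,\qquad w\coloneqq MF,\qquad z\coloneqq x_0-G+MF.
\]
Part (i) follows from the bounds for $a$ and $c$. On $E$ the two expressions in (ii) equal $\sigma-e$ and $j-e$. Outside $E$ they equal $-M\nabla F$ and $\nabla G-M\nabla F$, which are $\lesssim(M+\eta^{-n})\eta^{3n}\lesssim\eta^n$. Part (iii) follows from $|F|\lesssim\eta(\1_E+\eta^{3n})$, from $\Div a=0$ and from \eqref{eq:divc}.
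\end{proof}

\subsection{Superposition of scales}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 2]
We superpose $J\coloneqq\eta^{2-n}$ copies of the structure from Proposition~\ref{prop:structure}. Note that $J\theta\to0$ and $J\eta^n\to0$ as $\eta\to0$.

\textbf{(1) The coefficients.} The periods $p_k$ will be reciprocals of integers. Let $K_k$, $\sigma_k$, $j_k$ be $K$, $\sigma$, $j$ evaluated at $(x,y)/p_k$. Let $w_k\coloneqq p_kw(\cdot/p_k)$, $z_k\coloneqq p_kz(\cdot/p_k)$ and $E_k\coloneqq p_kE$. All cut-offs below are smooth with values in $[0,1]$. We fix a cut-off $\zeta_0(y)$ with compact support in the unit cube and $\int\zeta_0\geq1/2$.

We start from $p_0\coloneqq1$ and $\Omega_1\coloneqq(0,1)^{n+1}$. Given the open set $\Omega_k$, we choose a cut-off $\zeta_k\in\mathrm C_c^\infty(\Omega_k)$ with $\|\1_{\Omega_k}-\zeta_k\|_2\leq\eta^n/M$. Then we choose $p_k\leq p_{k-1}/2$ so small that
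\begin{equation}\label{eq:small}
\|w_k\|_\infty\leq\eta^np_{k-1}\quad\&\quad\big(\|w_k\|_\infty+\|z_k\|_\infty+p_k\big)\sum_{l=0}^k\|\nabla\zeta_l\|_\infty\leq\eta^n,
\end{equation}
and we put $\Omega_{k+1}\coloneqq\Omega_k\setminus E_k$. The sets $\Omega_k\cap E_k$ are disjoint and have measure at most $\theta$. We work with the skew-Hermitian matrix function
\[
\mathbf K\coloneqq\sum_{k=1}^J\1_{\Omega_k}K_k,\qquad|\mathbf K|\lesssim M,
\]
and with the corresponding $\psi_t$.

\textbf{(2) The test pairs.} Fix $k\leq J$ and let sums run over $k<l\leq J$. We set
\[
\zeta\coloneqq\zeta_0\zeta_k,\qquad\hat z\coloneqq\zeta\Big(z_k+\sum_l\zeta_lw_l\Big),\qquad\hat\jmath\coloneqq\zeta\Big(j_k+\sum_l\1_{\Omega_l}(\sigma_l-e)\Big).
\]
By Proposition~\ref{prop:structure}~(i) we have $\|\hat\jmath-\zeta e\|_2\lesssim(J\theta)^{1/2}$. Since $|\Omega_k|\geq1-J\theta$, it follows for small $\eta$ that
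\begin{equation}\label{eq:coupling}
\Big|\int e\cdot\hat\jmath\Big|\geq\frac14.
\end{equation}
On $\Omega_l\cap E_l$ with $l>k$ we have $\mathbf K=K_l$ and $\hat\jmath=\zeta\sigma_l$. On the rest of $\Omega_k$ we have $\mathbf K=K_k$ and $\hat\jmath=\zeta j_k$. Consequently,
\begin{align*}
(1+\mathbf K)\hat\jmath-\nabla\hat z={}&\zeta\big((1+K_k)j_k-\nabla z_k\big)+\zeta\sum_l\1_{\Omega_l}\big((1+K_l)\sigma_l-e-\nabla w_l\big)\\
&+\zeta\sum_l(\1_{\Omega_l}-\zeta_l)\nabla w_l-z_k\nabla\zeta-\sum_lw_l\nabla(\zeta\zeta_l).
\end{align*}
For the first line we use Proposition~\ref{prop:structure}~(ii) and the disjointness of the sets $\Omega_l\cap E_l$. For the second we use $|\nabla w_l|\lesssim M$, the choice of $\zeta_l$ and \eqref{eq:small}. We obtain
\begin{equation}\label{eq:mismatch}
\|(1+\mathbf K)\hat\jmath-\nabla\hat z\|_2\lesssim(J\theta)^{1/2}+J\eta^n,
\end{equation}
which tends to $0$ with $\eta$.

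Since $M\eta\,\theta^{1/2}=\eta^{-2}(J\theta)^{1/2}$, Proposition~\ref{prop:structure}~(iii) and \eqref{eq:small} give
\[
\|\hat z\|_2\lesssim p_k\big(1+M\eta\,\theta^{1/2}+J\eta^n\big)\lesssim\eta^{-2}p_k.
\]
The fields $\1_{\Omega_l}(\sigma_l-e)$ are divergence free, because they depend only on $x$ and have only $y$-components. The $\rL^2$-norm of $\Phi_n$ on the unit cube is $\eta^{-n/2}$. Therefore
\[
\|\Div\hat\jmath\|_2\lesssim\eta\,p_k^{-1}+\|\nabla\zeta\|_\infty\lesssim\eta\,p_k^{-1}.
\]

\textbf{(3) Conclusion.} For $\eta^{-3/2}p_k<t<2\eta^{-3/2}p_k$ we have shown that
\[
t^{-1}\|\hat z\|_2+t\|\Div\hat\jmath\|_2\lesssim\eta^{-1/2}.
\]
Lemma~\ref{lem:test}, \eqref{eq:coupling} and \eqref{eq:mismatch} give $\|\psi_t\|_2^2\gtrsim\eta$ for these $t$, once $\eta$ is small in terms of $d$. The $J$ intervals are disjoint, so
\[
\int_0^\infty\|\psi_t\|_2^2\,\frac{\mathrm dt}t\gtrsim J\eta=\eta^{3-n}=M^{2-14/(n+4)}.
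\]
By Lemma~\ref{lem:laminate} there is $C=C(d)$ with $\cC_d(CM)\gtrsim M^{3/2-7/(n+4)}$, and we have $n+4\geq d/2$. Consecutive admissible values of $M$ have bounded ratios, $\cC_d$ is increasing and $\cC_d\geq1$. Hence $\cC_d(\kappa)\gtrsim\kappa^{3/2-14/d}$ for all $\kappa\geq1$. For $d<8$ this bound is contained in part~1.
\end{proof}

\begin{remark}\label{rem:dynamic}
The lower bounds are local. By scaling, $v$ and all test pairs can be placed in any given ball, and Lemmas~\ref{lem:test} and~\ref{lem:laminate} use only the weak formulation of the resolvent equation. So Theorem~\ref{thm:lower} also holds for the operators with mixed and dynamical boundary conditions in \cite{BER}, provided that the open set contains a ball that avoids the dynamical part. We have proved the upper bound only on $\R^d$.
\end{remark}

\end{document}
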